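\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ver}{\mathrm{ver}}
\newcommand{\hor}{\mathrm{hor}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\eps}{\epsilon}

\title{Columnar order for hard squares of every size on the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

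\begin{abstract}
We consider random packings of $k\times k$ squares on $\Z^2$ at fugacity $\lambda$. The rows or columns of a close packing can slide, and the model is expected to be a columnar liquid crystal when $\lambda$ is large. Hadas--Peled proved this for $k=2$ using reflection positivity, which is not available for larger squares. We prove it for every $k\ge3$. At large fugacity there are exactly $2k$ extremal periodic Gibbs measures. Each breaks the rotation symmetry and the translation symmetry along one axis, is invariant under all translations along the other axis, and has exponentially decaying correlations. The proof is a contour argument. Its main new ingredient is an exploration procedure that encodes an arbitrary packing and loses nothing on columnar ones. This yields a Peierls estimate although the interfaces between phases cost only entropy.
\end{abstract}

\section{Introduction}

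A columnar liquid crystal is periodic across a family of columns and fluid along them. One of the simplest candidates for such a phase is the gas of identical hard squares on the square lattice. The model has no preferred axis and no interaction apart from the hard core. In a close packing, however, every column of squares can slide, and so can every row. At high density the system is expected to choose one axis and one family of columns, and to let those columns slide almost independently. This picture is supported by simulations~\cite{FAL,NR} and high-activity expansions~\cite{RD}.

The rigorous high-density theory of hard-core lattice gases~\cite{JLeb,MSS} excludes sliding. Hadas--Peled~\cite{HP} overcame this restriction for $2\times2$ squares by means of the chessboard estimate. He~\cite{He1} adapted their framework to prove nematic order in a monomer-dimer model of Heilmann--Lieb~\cite{HL}, and has since treated further models from the same reflection-positive family~\cite{He2,He3}. For $k\ge3$, a $k\times k$ square can straddle a reflection line asymmetrically, and this route is closed.

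Pirogov--Sinai theory does not need reflection positivity. It has been implemented for long rods~\cite{DG} and for strongly attracting dimers~\cite{JL}; see also~\cite{He4}. In those models each particle has an orientation, so neighboring particles reveal where an interface lies. A square has no orientation, and a close-packed patch of any size can belong to a phase of either direction. The difficulty of setting up contour methods for hard-core liquid crystals is singled out in~\cite{He1} as the main reason for the scarcity of results. See also the survey of open cases in~\cite[Section~10]{HP}.

This paper constructs a contour theory for hard squares and uses it to determine their periodic Gibbs measures at high fugacity for all $k\ge3$. The case $k=3$ is also the lattice gas of disks with exclusion distance $3$, one of the sliding cases left aside in~\cite{MSS}.

The argument starts by exploring a packing from its lower left corner. Apart from steps that cost at most one bit each, the exploration only ever chooses between a tile, a gap in a column, and a gap in a row. In a suitable normalization these have weights $1-q$, $q$ and $q$, where $q\approx\lambda^{-1/k}$. A columnar phase uses only one kind of gap, so its weights add up to exactly one. Near an interface we show that both kinds of gap can be given a much smaller weight. The total is then less than one, and the Peierls estimate follows (Theorem~\ref{thm:peierls}). To remove a contour we must also compare the partition functions of different phases in its interior. We do this by induction on the diameter, using disagreement percolation in place of a cluster expansion.

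Several ideas are borrowed. That an interface forces a mesoscopic region with too little entropy is the central insight of Hadas--Peled~\cite{HP}, and we also use their notion of a rare set. Expanding around a restricted ensemble goes back to~\cite{BKL}, the induction with truncated partition functions follows Zahradn\'ik~\cite{Zah}, and the exchange of two independent samples is due to van den Berg~\cite{vdB}.

\paragraph{Model and main results}

Fix $k\ge3$. The \textbf{tile} with \textbf{root} $p=(p_1,p_2)\in\Z^2$ is $T_p:=p+\{0,\dots,k-1\}^2$. A \textbf{packing} is a set $\omega\subset\Z^2$ of roots whose tiles are pairwise disjoint. In finite volume a packing has weight $\lambda^{|\omega|}$, and Gibbs measures are defined by the Dobrushin--Lanford--Ruelle equations. A measure is \textbf{periodic} if it is invariant under a finite-index subgroup of $\Z^2$.

The $2k$ \textbf{phases} are the symbols $(\ver,a)$ and $(\hor,a)$ with $0\le a<k$. A site $p$, or the tile $T_p$, is \textbf{aligned} with $(\ver,a)$ if $p_1\equiv a\pmod k$, and with $(\hor,a)$ if $p_2\equiv a\pmod k$. The tiles aligned with a phase $\alpha$ lie in parallel strips of width $k$. Let $\nu_\alpha$ be the law of the packing in which all tiles are $\alpha$-aligned and these strips carry independent stationary one-dimensional gases at fugacity $\lambda$; see Section~\ref{sec:reference}.

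\begin{theorem}[Columnar order]\label{thm:main}
For every $k\ge3$ there exist $\lambda_0,C,c>0$ such that, for all $\lambda\ge\lambda_0$, there are $2k$ distinct Gibbs measures $\mu_\alpha$, indexed by the phases, with the following properties.
\begin{enumerate}
\item\label{it:inv} Each $\mu_\alpha$ is extremal. The measure $\mu_{(\ver,0)}$ is invariant under $k\Z\times\Z$, and the others are its images under translations and the reflection $(x,y)\mapsto(y,x)$.
\item\label{it:local} If $A$ is a square of side at most $\lambda^{1/k}\log\lambda$, then the laws of $\omega\cap A$ under $\mu_\alpha$ and $\nu_\alpha$ are within $\lambda^{-c}$ in total variation. In particular,
\[
\mu_\alpha(p\in\omega)=\begin{cases}1/k+O(\lambda^{-c})&\text{if $p$ is $\alpha$-aligned},\\ O(\lambda^{-c})&\text{otherwise}.\end{cases}
\]
\item\label{it:decay} Let $f,g$ take values in $[-1,1]$ and depend only on $\omega\cap A$ and $\omega\cap A'$, respectively, where $A$ is finite. Then
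\[
|\Cov_{\mu_\alpha}(f,g)|\le C|A|\exp\big(-c\lambda^{-1/k}\operatorname{dist}(A,A')\big).
\]
\end{enumerate}
Moreover, every periodic Gibbs measure is a convex combination of the $\mu_\alpha$.
\end{theorem}

In particular, no periodic Gibbs measure at large fugacity is a crystal.

\paragraph{Organization of the paper}

Section~\ref{sec:prelim} fixes notation and describes the exploration. Section~\ref{sec:1d} treats a single column and deduces a decoupling estimate. Section~\ref{sec:peierls} defines contours and proves the Peierls estimate. Section~\ref{sec:absence} compares the phases and proves Theorem~\ref{thm:main}. Section~\ref{sec:remarks} explains where $k\ge3$ enters and what is left open.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\lambda$ is large in terms of $k$. The positive constants $C,c$ depend only on $k$ and may change from line to line. Distances are taken in the sup-norm. We write $x=e^{\pm\delta}y$ for $e^{-\delta}y\le x\le e^{\delta}y$.

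\subsection{Weights and Gibbs measures}

A site covered by no tile is a \textbf{vacancy}. Define $q\in(0,1)$ and $\eps$ by
\begin{equation}\label{eq:q}
\lambda=(1-q)/q^k,\qquad \eps:=q^{1/k}.
\end{equation}
Then $q\sim\lambda^{-1/k}$. In a fixed region, the weight $\lambda^{|\omega|}$ is proportional to the product of $1-q$ per tile and $\eps$ per vacancy.

We call a $\sigma$-finite measure $\fm$ on packings \textbf{Gibbsian} if
\begin{equation}\label{eq:dlr}
\fm(F,\ \omega\cap A=\zeta)=\lambda^{|\zeta|}\,\fm(F,\ \omega\cap A=\emptyset,\ \omega\cup\zeta\text{ is a packing})
\end{equation}
for all finite $A\subset\Z^2$, all $\zeta\subset A$ and all events $F$ determined by $\omega\setminus A$. The Gibbs measures are the Gibbsian probability measures. We use two standard facts~\cite{Geo}: a translation-invariant Gibbs measure exists, and a Gibbs measure conditioned on a tail event of positive probability is a Gibbs measure.

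\subsection{Basic definitions}

We identify a site $z$ with the unit square $z+[0,1]^2$. A tile \emph{meets} a set of sites if they have a site in common. A \textbf{wall} of a packing is a horizontal or vertical segment with integer endpoints that is disjoint from the interior of every tile. A wall \emph{spans} a rectangle if it lies in the closed rectangle and joins two opposite sides.

\paragraph{Length scales}
Put $t:=\log(1/q)$ and
\begin{equation}\label{eq:scales}
w:=k\lceil t^2\rceil,\qquad \rho:=w^2,\qquad \ell:=w\Big\lfloor\frac{\eta}{qw}\Big\rfloor,\qquad R:=\ell\Big\lceil\frac{Kt}{q\ell}\Big\rceil .
\end{equation}
The constants $K$ and $\eta$ depend only on $k$ and are chosen in~\eqref{eq:K} and~\eqref{eq:eta}. Thus $w\ll\rho\ll\ell\sim\eta/q$ and $R\sim Kt/q$. We use the following grids, each with a corner at the origin:
\begin{center}
\begin{tabular}{ll}
\textbf{pixels} & $w\times w$,\\
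\textbf{vertical bars} & width $w$ and height $\ell$,\\
\textbf{horizontal bars} & width $\ell$ and height $w$,\\
\textbf{blocks} & $\ell\times\ell$,\\
\textbf{boxes} & $R\times R$.
\end{tabular}
\end{center}
For a pixel $P$, let $P^{(j)}$ be the square of $(2j+1)^2$ pixels centered at $P$.

\paragraph{Sets of boxes}
Distances between boxes are measured in units of $R$. Two boxes are adjacent if they share a side or a corner, and connectivity refers to this adjacency. We identify a set of boxes with its union, but $|D|$ denotes the number of boxes in $D$. Let $D^{(j)}$ be the set of boxes within distance $j$ of $D$, and put
\[
\partial D:=D^{(1)}\cap(D^c)^{(1)},\qquad D^-:=D\setminus\partial D.
\]
A finite set is \textbf{full} if its complement is connected. The \textbf{hull} of a finite set is the complement of the infinite component of its complement. The hulls of two disjoint finite connected sets are nested or disjoint. If $D$ is full and connected, then $\partial D$ is connected~\cite{Tim}.

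\subsection{Exploring a packing}\label{sec:explore}

Let $\Lambda$ be a rectangle of sites, ordered coordinatewise. Let $\cA$ be a set of \textbf{admissible} sites, with $T_p\subset\Lambda$ for all $p\in\cA$. The bottom row of $T_p$ is called the \textbf{column gap} at $p$, and the left column of $T_p$ the \textbf{row gap} at $p$. Suppose that at each site one of the two has been declared \emph{preferred}.

We explore a packing $\zeta\subset\cA$ by growing a set $Y$ from $\emptyset$ to $\Lambda$. A \emph{corner} is a minimal element of $\Lambda\setminus Y$. A corner $p$ is \emph{supported} if the $k$ sites directly below $T_p$ and the $k$ sites directly to its left all lie in $Y\cup\Lambda^c$. At each step we apply the first of the following rules that is available, at the leftmost possible place.
\begin{enumerate}
\item[(S0)] If some corner is not admissible, add it to $Y$.
\item[(S1)] If some corner $p$ is supported, add $T_p$ if $p\in\zeta$. Otherwise add whichever of the two gaps at $p$ is entirely vacant, and the preferred one if both are.
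\item[(S2)] Take two consecutive corners $p,p'$ with $T_p\cap T_{p'}\ne\emptyset$, and add the first of them that is vacant.
\end{enumerate}
The rule and its location depend only on $Y$. The three rules have one, three and two possible outcomes, respectively. A site added by (S0) or (S2) is called a \textbf{single}.

\begin{lemma}\label{lem:explore}
The exploration is well defined. Suppose that, for each $Y$, the possible outcomes are given nonnegative scores with sum at most $e^{\kappa(Y)}$. Let $\Pi(\zeta)$ be the product, over the steps exploring $\zeta$, of the score of the outcome times $e^{-\kappa(Y)}$. Then $\sum_{\zeta\subset\cA}\Pi(\zeta)\le1$.
\end{lemma}

\begin{proof}
We check inductively that $Y$ is a down-set of $\Lambda$ and a union of tiles and vacancies. Given this, every corner is a vacancy or a root. So (S0) adds a vacancy, and at least one of the two sites in (S2) is vacant.

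In (S1), a tile meeting $T_p$ avoids $Y\cup\Lambda^c$. Since $p$ is supported, the root of that tile lies in $T_p$. There is therefore at most one such tile. If its root is not $p$, it misses the bottom row or the left column of $T_p$. Each of the three outcomes leaves a down-set, again because $p$ is supported.

It remains to see that some rule applies. List the corners $p^1,\dots,p^m$ from left to right, so that their heights decrease. The corner $p^i$ is supported from below if $i=m$ or $p_1^{i+1}\ge p_1^i+k$. It is supported from the left if $i=1$ or $p_2^{i-1}\ge p_2^i+k$. Take the least $i$ satisfying the first condition. If the second condition fails, then $T_{p^{i-1}}$ and $T_{p^i}$ overlap.

Finally, the normalized scores are sub-probabilities on a finite decision tree, and distinct packings lead to distinct leaves.
\end{proof}

\subsection{Rare sets}

Following~\cite{HP}, a random set $\cB$ of boxes is \textbf{$\delta$-rare} if $\PP(J\subset\cB)\le\delta^{|J|}$ for every finite $J$. A union of three $\delta$-rare sets is $3\delta^{1/3}$-rare, by a union bound over the partitions of $J$ into three parts.

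\begin{lemma}\label{lem:rare}
Let $\cB$ be $\delta$-rare with $\delta$ small, and let $r\ge0$. The probability that the hulls of the components of $\cB$ cover a path from a given box to a box at distance at least $r$ is at most $(C\delta)^{r+1}$.
\end{lemma}

\begin{proof}
At most $C^m$ connected sets of $m$ boxes have a given box in their hull. Hence, almost surely, all components are finite and every box lies in finitely many hulls. The maximal hulls are disjoint. No two of them are adjacent, because the boxes of a hull adjacent to its complement belong to the component itself. The path therefore lies in one hull, whose component has at least $r+1$ boxes.
\end{proof}

\section{One-dimensional systems}\label{sec:1d}

\subsection{Renewal estimates}

Consider the renewal process on $\Z$ whose steps are $k$ with probability $1-q$ and $1$ with probability $q$. We view a long step as a tile in a column and a short step as a gap. Let $r_m$ be the probability that the process started at $0$ visits $m$. By~\eqref{eq:q}, the gas of tiles in a column segment of height $m$ is this process conditioned to visit $m$. A \textbf{break} of a column is an integer height that is not in the interior of one of its tiles.

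\begin{lemma}\label{lem:1d}
\begin{enumerate}
\item There is $\bar r\ge1/k$ such that $|r_m-\bar r|\le Ce^{-cqm}$ for all $m$.
\item Take independent gases on two segments of height at least $C/q$, both containing a given interval of length $m$. They have a common break in that interval except with probability $Ce^{-cqm}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Run two independent renewal processes from arbitrary starting points, and consider an interval of length $h=\lceil1/q\rceil$ above both. Condition on the processes up to their first points in the interval. Let $j\in\{0,\dots,k-1\}$ be the residue of the second point minus the first. With probability at least $c$, the first process makes exactly $j$ short steps in the interval, all among its next $\lfloor h/2k\rfloor$ steps, and the second makes none. The two then share a point in the interval. Iterating, they share a point in an interval of length $m$ except with probability $Ce^{-cqm}$.

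Letting the processes coalesce at their first common point gives $|r_m-r_{m'}|\le Ce^{-cqm}$ for $m'\ge m$. The limit $\bar r$ is at least $1/k$, since any $k$ consecutive nonnegative integers contain a point of the process. This proves the first item. For the second, each process is conditioned on an event of probability at least $1/(2k)$.
\end{proof}

We fix $K$ so large that, for all $m\ge R/2$,
\begin{equation}\label{eq:K}
r_m=e^{\pm q^3}\bar r,\qquad\text{and the bound in Lemma~\ref{lem:1d}(2) is at most }q^3 .
\end{equation}

\subsection{Reference measures and decoupling}\label{sec:reference}

For $\alpha=(\ver,a)$, the \emph{columns} are the strips $[a+jk,a+(j+1)k]\times\mathbb R$. Under $\nu_\alpha$ they carry independent stationary copies of the renewal process. Horizontal phases are obtained by exchanging the coordinates. We add misaligned tiles to $\nu_\alpha$ by setting
\begin{equation}\label{eq:M}
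M_\alpha(E):=\sum_\zeta\lambda^{|\zeta|}\,\nu_\alpha(\omega\cup\zeta\text{ is a packing that belongs to }E),
\end{equation}
where $\zeta$ runs over the finite sets of sites that are not $\alpha$-aligned. By~\eqref{eq:q}, $\nu_\alpha$ satisfies~\eqref{eq:dlr} for aligned $\zeta$, so $M_\alpha$ is Gibbsian. Lattice symmetries permute the measures $M_\alpha$ as they permute the phases.

Put $s_{(\ver,a)}:=(a,0)$ and $s_{(\hor,a)}:=(0,a)$. A box $B$ is \textbf{$\alpha$-clean} if all roots in $B+s_\alpha$ are $\alpha$-aligned, and \textbf{$\alpha$-dirty} otherwise. Let $\Cl_\alpha(D)$ be the event that all boxes of $D$ are $\alpha$-clean.

\begin{lemma}[Decoupling]\label{lem:decouple}
Let $\fm$ be Gibbsian and $D$ be a finite set of boxes. Let $E$ be determined by the roots in $D^-+s_\alpha$, and $F$ by the roots outside $D^{(1)}+s_\alpha$. Then
\[
\fm\big(E\cap\Cl_\alpha(\partial D)\cap F\big)=e^{\pm q|\partial D|}\;M_\alpha\big(E\cap\Cl_\alpha((D^-)^c)\big)\;\fm\big(\Cl_\alpha(D^{(1)})\cap F\big).
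\]
\end{lemma}

\begin{proof}
Say $\alpha$ is vertical. Let $\mathcal W$ be the event that no tile crosses the boundary of $D+s_\alpha$. Fix the roots outside $\partial D+s_\alpha$ and impose $\Cl_\alpha(\partial D)$. By~\eqref{eq:dlr}, the remaining tiles form independent gases on column segments, and no tile crosses the vertical part of the boundary.

The horizontal part of the boundary crosses the columns at $j\le2R|\partial D|$ places. Within a column these places are at distance at least $R/2$ from one another and from the ends of the segments. A segment of height $m$ that they divide into pieces $m_0,\dots,m_i$ has breaks at all of them with probability $r_{m_0}\cdots r_{m_i}/r_m$. By~\eqref{eq:K}, the conditional probability of $\mathcal W$ is $e^{\pm q|\partial D|/4}\,\bar r^{\,j}$.

On $\mathcal W$ the weight factorizes over the inside and the outside of $D+s_\alpha$. Hence
\[
\fm\big(E\cap\Cl_\alpha(\partial D)\cap F\big)=e^{\pm q|\partial D|/4}\,Z(E)\,Z'(\fm,F),
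\]
where $Z(E)$ does not depend on $(\fm,F)$ and $Z'(\fm,F)$ does not depend on $E$. Apply this to the four combinations of $E$ or $\Cl_\alpha(D^-)$ with $(\fm,F)$ or $(M_\alpha,\Cl_\alpha((D^{(1)})^c))$. The lemma follows, since $M_\alpha$ gives mass one to the event that all boxes are clean.
\end{proof}

\section{Characterization of columnar order}\label{sec:peierls}

\subsection{Good boxes and contours}\label{sec:contours}

In a vertical phase, vertical walls are everywhere, while a horizontal wall of length $w$ requires about $w/k$ columns to break at the same height. The following definitions use this to detect the phase. Put $b:=2k+2$.

\begin{itemize}
\item A vacancy is \textbf{crowded} if it lies in some $\rho\times\rho$ square containing at least $2k+1$ vacancies.
\item A vertical bar is \textbf{split} if a horizontal wall spans it. It is \textbf{exposed} if one of its translates by $(iw,j\ell)$, with $|i|\le b$ and $|j|\le1$, is split. For horizontal bars we exchange the coordinates.
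\item A pixel, and each of its sites, is \textbf{neutral} if both of the following hold. Its vertical bar, or the one directly above or below, is split. Its horizontal bar, or the one directly to the left or right, is split.
\item A block has \textbf{vertical type} if at least half of its horizontal bars are split, and \textbf{horizontal type} otherwise. It is \textbf{porous} if it contains at least $\ell^2/(8w^2)$ crowded vacancies.
\item A box $B$ is \textbf{$\alpha$-good} if $B^{(1)}$ contains no crowded vacancy, meets only $\alpha$-aligned tiles, and contains no split bar of the direction of $\alpha$. We call $\alpha$ its \textbf{label}. A box that is good for no phase is \textbf{bad}.
\end{itemize}

Let $B$ be $\alpha$-good and $\beta\ne\alpha$. A bar of the direction of $\alpha$ in the middle of $B$ meets some tile and is not split, so it meets a tile that is not $\beta$-aligned. Consequently $B$ is $\alpha$-clean and $\beta$-dirty, labels are unique, and adjacent good boxes have the same label. Note also that a good box contains no neutral site, and the type of its blocks is the direction of its label.

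\begin{lemma}\label{lem:rigid}
\begin{enumerate}
\item A pixel spanned by no wall contains a vacancy.
\item Let $P$ be a pixel whose vertical bar is not exposed, and suppose that $P^{(b)}$ contains at most $2k$ vacancies. Then all tiles meeting $P^{(1)}$ are aligned with one vertical phase. The same holds with the coordinates exchanged.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $p_1\bmod k$ the \emph{offset} of $T_p$. Along a row of sites, the offset increases from one tile to the next by the number of vacancies between them. Consider a rectangle that contains no vacancy and is spanned by no horizontal wall. Any two consecutive rows of it share a tile, so all tiles meeting it have the same offset. If the rectangle is a pixel, it is then spanned by a vertical wall. This proves the first item.

For the second, $P^{(b)}$ has $2k+1$ columns of pixels on each side of $P^{(1)}$. On each side we choose one without vacancies. Each of the two has a constant offset, and a row without vacancies shows that the two offsets agree. So, in every row, the number of vacancies between the two is a multiple of $k$. A tile with another offset that meets $P^{(1)}$ would make this number positive in each of its $k$ rows. That requires $k^2>2k$ vacancies.
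\end{proof}

\begin{lemma}\label{lem:blocks}
\begin{enumerate}
\item If a block of horizontal type is not porous, at least half of its vertical bars are split.
\item If two blocks of different types share a side and neither is porous, their union contains at least $\ell^2/4$ neutral sites.
\item If $B$ is bad, then $B^{(2)}$ contains a crowded vacancy or at least $w\ell/2$ neutral sites.
\end{enumerate}
\end{lemma}

\begin{proof}
If more than half of the bars of each direction in a block are not split, the block contains at least $\ell^2/(4w^2)$ vacancies by Lemma~\ref{lem:rigid}(1). At most $2k(2\ell/\rho)^2\le\ell^2/(8w^2)$ of them are not crowded, so the block is porous. This proves the first item.

For the second, take the rows of the split horizontal bars in the block of vertical type, and the columns of the split vertical bars in the other block. The pixels where they intersect are neutral.

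For the third, suppose that $B^{(2)}$ has no crowded vacancy. If its blocks do not all have the same type, use the second item. Suppose that they all have vertical type. Some vertical bar in $B^{(2)}$ is split, since otherwise $B$ would be good by Lemma~\ref{lem:rigid}(2). At least half of the pixels of this bar are neutral. By the first item, the same argument applies to the horizontal type.
\end{proof}

Join two bad boxes if their distance is at most $12$, and call the resulting components \textbf{cores}. Let $\cK$ be a finite core. The boxes of $\cK^{(12)}\setminus\cK$ are good, and $\cK^{(6)}$ is connected. If $D$ is a component of the complement of $\cK^{(6)}$, then $\partial D$ is a connected set of good boxes. It carries a single label, which we give to all boxes of $D$. Now every box outside $\cK$ has a label, and adjacent boxes outside $\cK$ have equal labels.

The core together with these labels is a \textbf{contour} $\gamma$. Its size is $|\gamma|:=|\cK|$, its \textbf{support} is $\cK^{(6)}$, and its hull is the hull of the support. Its \textbf{exterior label} is the label of the distant boxes. Distinct contours of a packing have disjoint supports. At most $C^m$ contours of size $m$ have a given box in their hull.

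Let $\cE_\gamma$ be the event that the boxes of $\cK$ are bad and those of $\cK^{(2)}\setminus\cK$ are good with the prescribed labels. It depends only on the tiles meeting $\cK^{(4)}$. Let $\cS_\gamma$ be the event that $\cE_\gamma$ holds and that, for every box $B\notin\cK$, all tiles meeting $B^{(1)}$ are aligned with the label of $B$.

\begin{theorem}[Peierls estimate]\label{thm:peierls}
If $\gamma$ is a contour with exterior label $\alpha$, then $M_\alpha(\cS_\gamma)\le q^{c|\gamma|}$.
\end{theorem}

The rest of this section proves Theorem~\ref{thm:peierls}. We first attach to each packing in $\cS_\gamma$ a short record. The record will tell the exploration where each kind of gap can occur, and where a wall lies ahead.

\subsection{The record of a packing}\label{sec:record}

Fix $\omega\in\cS_\gamma$. Let $X$ be the set of crowded vacancies in $\cK$, let $N$ be the set of neutral sites in $\cK$, and put
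\[
n:=\frac{|N|+w^2|X|}{w\ell}.
\]
Replacing $\cK$ by $\cK^{(2)}$ would change neither $X$ nor $N$. Hence Lemma~\ref{lem:blocks}(3) gives
\begin{equation}\label{eq:size}
|\gamma|\le C\big(|X|+|N|/(w\ell)\big).
\end{equation}

The \textbf{direction} of a site is the type of its block if the site is in $\cK$, and the direction of the label of its box otherwise. Let $\cU$ be the set of exposed bars in $\cK$ whose direction is the type of their block, and let $U$ be their union. Then $N\subset U$.

We next select some walls. Let $S$ be a block of vertical type that meets $U$, and let $S'$ be the block on its right.
\begin{enumerate}
\item[(W1)] For each bar of $\cU$ in $S$, select the highest horizontal wall spanning it and the highest horizontal wall spanning the bar above it, whenever these exist.
\item[(W2)] If at least half of the vertical bars of $S'$ are exposed, select the rightmost vertical wall spanning each split horizontal bar of $S$ and of $S'$.
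\item[(W3)] Otherwise, call a pixel $P$ \emph{spoiled} if $P^{(b)}$ contains a crowded vacancy. Among the vertical bars of $S'$ that are not exposed, take one with the fewest spoiled pixels. By Lemma~\ref{lem:rigid}(2), each maximal run of unspoiled pixels in it is spanned by a vertical wall. Select one such wall per run.
\end{enumerate}
Blocks of horizontal type are treated with the coordinates exchanged. All choices follow a fixed rule.

The \textbf{record} $\cR$ consists of the bars in $\cU$, the selected walls, and the pairs of blocks of different types that share a side and are not both outside $\cK$. Together with $\gamma$, it determines the direction of every site.

A site $z$ is \textbf{vertically damped} if a selected horizontal wall passes directly above it at a height in $(z_2,z_2+2\ell]$. It is \textbf{horizontally damped} if the same holds for a selected vertical wall on its right.

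Finally, consider a tile contained in a neutral pixel. Each of the two walls that make the pixel neutral passes on one side of the tile. This puts the tile in at least one of four classes. In the \emph{upper right class}, the horizontal wall is above the tile and the vertical wall is on its right.

\begin{lemma}\label{lem:record}
There is a constant $C_1$, depending only on $k$ and not on $\eta$ or $K$, such that the following hold.
\begin{enumerate}
\item $|\cR|\le C_1n$. In particular, $|U|\le C_1(|N|+w^2|X|)$.
\item At most $C_1(\ell n+w^2|X|)$ sites of $U$ are damped in neither direction.
\item If the upper right class is a largest one, then at least $|N|/(8k^2)-C_1w^2|X|$ roots of $\omega$ are damped in both directions.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) There are at most $8w^2|X|/\ell^2\le8nw/\ell$ porous blocks in $\cK^{(2)}$. Each accounts for at most $C\ell/w$ entries of the record, so we may ignore them. By Lemma~\ref{lem:blocks}(1), the two types then play symmetric roles. By Lemma~\ref{lem:blocks}(2), there are at most $Cn$ pairs of blocks in the record.

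Let $S$ have vertical type. A bar of $\cU$ in $S$ has a split translate as in the definition of an exposed bar. The pixels in the column of this translate and in the rows of the split horizontal bars of $S$ are neutral. They cover at least $w\ell/2$ sites, and each pixel is used by boundedly many bars. Thus $|\cU|\le Cn$, which also bounds the number of walls from (W1).

If (W2) applies to $S$, then the split translates of the exposed bars of $S'$ occupy at least $c\ell/w$ of the pixel columns through $S'$. Intersecting these with the same rows gives $c\ell^2$ neutral sites in $S'$. So (W2) is applied at most $Cnw/\ell$ times, and it selects at most $Cn$ walls.

If (W3) applies and $S'$ has $v$ spoiled pixels, the chosen bar has at most $2vw/\ell$ of them. So at most $1+2vw/\ell$ walls are selected. The numbers $v$ add up to at most $C|X|$, and $S$ contains a bar of $\cU$. The total is again at most $Cn$.

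(2) For each application of (W3), take the pixel rows of $S$ in which the chosen bar is spoiled (pixel columns, if $S$ has horizontal type). Let $Z$ be the union of all of these. By the last paragraph, $|Z|\le Cw^2|X|$. The remaining sites of such a block are damped by the walls from (W3).

Suppose that $z\in U\setminus Z$ is damped in neither direction. Then (W1) and (W2) were applied to its block. If a horizontal wall spans the pixel of $z$, then the highest wall spanning the vertical bar of $z$ is selected. That wall is not above $z$, so it spans the same pixel. Vertical walls are similar. Thus the pixel of $z$ is spanned either by a selected wall of length $w$ or by no wall at all.

There are at most $Cn$ pixels of the first kind. Each pixel of the second kind contains a vacancy. A bar contains at most $4k\ell/\rho$ vacancies that are not crowded, so $U$ has at most $|X|+Cn\ell/\rho$ pixels of the second kind. Multiplying by $w^2=\rho\le\ell$ gives the claim.

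(3) A pixel without crowded vacancies contains at least $w^2/(2k^2)$ tiles. So the upper right class has at least $(|N|-w^2|X|)/(8k^2)$ members. Their roots lie in $U$. By (W1)--(W3), those outside $Z$ are damped in both directions.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:peierls}}

Fix the constants
\begin{equation}\label{eq:eta}
\theta:=\min\Big\{\frac14,\frac1{32k^2C_1}\Big\},\qquad \Theta:=\theta^{-k},\qquad \eta:=\frac1{4k\Theta^k}.
\end{equation}

\paragraph{Reduction to a finite sum}
By symmetry we may take $\alpha$ vertical. Reflections in the coordinate axes preserve the grids and the definitions of Section~\ref{sec:contours}, and they permute the four classes. At the cost of a factor $4$, we may therefore restrict $\cS_\gamma$ to packings whose upper right class is a largest one.

Let $\Lambda_0$ be a rectangle whose vertical sides lie between columns, and which contains the hull of $\gamma$ with a margin of several boxes. Condition $\nu_\alpha$ on the tiles rooted below $\Lambda_0$, and let $G$ be the set of sites of $\Lambda_0$ that these do not cover. By the renewal property, \eqref{eq:q} and~\eqref{eq:M}, the mass we must bound is an average over $G$ of
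\[
\sum_\zeta W(\zeta),\qquad W(\zeta):=(1-q)^{|\zeta|}\,\eps^{\#\{\text{vacancies of $\zeta$ in }G\}}.
\]
Here $\zeta$ runs over the possible values of $\omega\cap\Lambda_0$. Tiles may protrude from the top of $\Lambda_0$, so we let $\Lambda$ be $\Lambda_0$ extended upward by $k$ rows. The sets $X$ and $N$ and the record $\cR$ are functions of $\zeta$.

\paragraph{The exploration}
Fix $X$ and $\cR$. Declare $p\in G$ admissible if
\begin{itemize}
\item $T_p$ is contained in $\Lambda$, avoids $X$, and crosses no selected wall, and
\item $p$ is aligned with the label of its box, in case this box is outside $\cK$.
\end{itemize}
Every $\zeta$ with the given $X$ and $\cR$ consists of admissible sites. Prefer the column gap at sites of vertical direction, and the row gap at the others.

We claim that, in exploring such a $\zeta$, a gap that is not preferred is taken only at sites of $U$. Suppose that $p$ has vertical direction and that the row gap at $p$ is taken. Then the column gap is not vacant, so $\zeta$ contains $p+(j,0)$ for some $0<j<k$. If $p$ is outside $\cK$, this is impossible, because both sites would be aligned with the same vertical phase. If $p\in\cK\setminus U$, then $p$ is a vacancy that is not crowded, so Lemma~\ref{lem:rigid}(2) applies to its pixel. All nearby tiles then lie in one family of columns, and the vacant row gap extends to a vacant $k\times k$ square. This makes $p$ crowded, a contradiction. The horizontal direction is symmetric.

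In particular, no row gap is taken near the boundary of $\Lambda$. Hence all gaps, and all singles added by (S2), lie in $G$. Let $\sigma$ be the number of singles in $G$. Every site of $X$ is a single, so
\begin{equation}\label{eq:W}
W(\zeta)=(1-q)^{|\zeta|}\,q^{\#\text{gaps}}\,\eps^{\sigma},\qquad \sigma\ge|X|.
\end{equation}

\paragraph{The scores}
If $z$ is not vertically damped, put $g(z):=1$. Otherwise let $y$ be the height of the first selected wall above $z$, and put
\[
g(z):=\begin{cases}\Theta&\text{if }z_2\equiv y-1\pmod k,\\ \theta&\text{otherwise.}\end{cases}
\]
Define $h(z)$ in the same way from horizontal damping. The outcome of (S0) has score $1$, and the outcomes of (S2) have score $1/2$ each. In a step (S1) at $p$, the tile, the column gap and the row gap have the respective scores
\[
1-q,\qquad q\prod_{z\in\text{gap}}g(z),\qquad q\prod_{z\in\text{gap}}h(z),
\]
except that the gap that is not preferred has score $0$ when $p\notin U$. Let $\kappa$ be the sum of the scores minus one, so that Lemma~\ref{lem:explore} applies. We bound first the product of the scores and then the sum of the $\kappa$.

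A \emph{vertical zone} is the set of vertically damped sites on one vertical line of sites that have the same first selected wall above them. It has at most $2\ell$ sites. The steps of the exploration divide this line into pieces of height $k$, from tiles and row gaps, and \emph{thin} pieces of height $1$, from column gaps and singles. By admissibility, no piece crosses the wall. If the wall is at height $y$, the thin pieces below it therefore occupy, in downward order, sites whose heights are congruent to $y-1,y-2,\dots$ modulo $k$. Call the zone \emph{active} if it contains $m\ge1$ thin pieces. The product of $g$ over them is then at least
\[
(\Theta\theta^{k-1})^{\lceil m/k\rceil}\ge e .
\]
The same applies to horizontal zones and $h$. Let $a$ be the total number of active zones. Each single contributes at most $\Theta^2$ to these products, so~\eqref{eq:W} gives
\begin{equation}\label{eq:scores}
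W(\zeta)\le(2\Theta^2\eps)^{\sigma}e^{-a}\prod\text{scores}\le(2\Theta^2\eps)^{|X|}\,\Pi(\zeta)\,\exp\Big(\sum\kappa-a\Big).
\end{equation}

Only steps (S1) have $\kappa\ne0$, and they occur at distinct sites. Consider first a step at $p$ in which no factor $\Theta$ appears in the two products. Then
\begin{equation}\label{eq:kappa}
\kappa\le\begin{cases}
0&\text{if }p\notin U,\\
\theta q&\text{if $p$ is damped in at least one direction},\\
-q/2&\text{if $p$ is damped in both directions},\\
q&\text{in all cases}.
\end{cases}
\end{equation}
If a factor $\Theta$ does appear, these bounds increase by at most $2q\Theta^k$. Say that $g(z)=\Theta$ for a site $z$ of the column gap at $p$. Since $p$ is supported, a piece of the vertical line through $z$ begins at height $z_2\not\equiv y\pmod k$. Hence the zone of $z$ is active. Each zone is responsible for at most $2k\ell$ steps in this way. The total increase is thus at most $4kq\ell\Theta^k a\le a$, by the choice of $\eta$.

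Every root of $\zeta$ is the site of a step (S1). So~\eqref{eq:kappa} and Lemma~\ref{lem:record} yield
\begin{align}
\sum\kappa-a&\le\theta qC_1\big(|N|+w^2|X|\big)+qC_1\big(\ell n+w^2|X|\big)-\frac q2\Big(\frac{|N|}{8k^2}-C_1w^2|X|\Big)\nonumber\\
&\le-\frac{q|N|}{32k^2}+C_1n+|X|,\label{eq:deficit}
\end{align}
where we used that $qw^2\to0$.

\paragraph{Summation}
By~\eqref{eq:scales}, $n\log R=o(q|N|+|X|)$ uniformly as $q\to0$. Together with $|\cR|\le C_1n$, \eqref{eq:scores} and~\eqref{eq:deficit}, this gives
\[
W(\zeta)\le\Pi(\zeta)\,R^{-3|\cR|}\,(C\eps)^{|X|}e^{-cq|N|}.
\]
Put $\xi:=q^{1/k-1/(3k^2)}$, so that $C\eps\le q^c\xi$. Since $qw\ell\gg t$, it follows from~\eqref{eq:size} that
\begin{equation}\label{eq:final}
W(\zeta)\le q^{c|\gamma|}\;\Pi(\zeta)\;R^{-3|\cR|}\;\xi^{|X|}.
\end{equation}

For fixed $X$ and $\cR$, the sum of $\Pi(\zeta)$ is at most $1$ by Lemma~\ref{lem:explore}. The entries of a record come from a set of at most $CR^3|\gamma|$ objects, so $\sum_\cR R^{-3|\cR|}\le e^{C|\gamma|}$.

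It remains to sum over $X$. Every point of $X$ lies in a $\rho\times\rho$ square containing at least $2k+1$ points of $X$. Choose a maximal subset $X_0\subset X$ with mutual distances greater than $2\rho$. Then $|X|\ge(2k+1)|X_0|$, and $X$ lies in a set of at most $25\rho^2|X_0|$ sites determined by $X_0$. Hence
\[
\sum_X\xi^{|X|}\le\sum_{X_0}(25\rho^2\xi)^{(2k+1)|X_0|}\Big(1+\frac1{25\rho^2}\Big)^{25\rho^2|X_0|}
\le\exp\Big(e\,(25\rho^2\xi)^{2k+1}R^2|\gamma|\Big)\le e^{|\gamma|}.
\]
The last step holds because $\xi^{2k+1}=q^{2+(k-1)/(3k^2)}$, while $\rho$ and $qR$ are bounded by powers of $t$. Summing~\eqref{eq:final} now gives $\sum_\zeta W(\zeta)\le(e^Cq^c)^{|\gamma|}$, which proves the theorem.\qed

\section{Absence of translational symmetry breaking along the columns}\label{sec:absence}

Let $D$ be a finite set of boxes and $L\in\{0,1,\dots,\infty\}$. Let $\Omega_\alpha^L(D)$ be the event that all $\alpha$-dirty boxes lie in $D$ and that their components have diameter less than $L$. Define
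\[
\Xi^L_\alpha(D):=M_\alpha(\Omega^L_\alpha(D))\in[1,\infty),\qquad \PP^L_{\alpha,D}:=M_\alpha(\,\cdot\mid\Omega^L_\alpha(D)).
\]
Thus $\PP^0_{\alpha,D}=\nu_\alpha$. The following proposition compares the phases.

\begin{proposition}\label{prop:ratio}
Let $C_0:=\sum_{r\ge0}2^{1-r}(2r+1)^2$. For every finite $L$ there is a number $\psi_L$ such that, for all phases $\alpha$ and all full sets $D$,
\[
\big|\log\Xi^L_\alpha(D)-\psi_L|D|\big|\le C_0|\partial D|.
\]
\end{proposition}

We prove it by induction on $L$ in Section~\ref{sec:induction}. The next three lemmas serve both in the induction and after it. They concern a probability measure $\PP$ in one of two settings:
\begin{enumerate}
\item[(i)] $\PP=\PP^L_{\alpha,D}$, where $D$ is full, and either $L=0$ or Proposition~\ref{prop:ratio} holds for $L-1$;
\item[(ii)] $\PP$ is a Gibbs measure, and Proposition~\ref{prop:ratio} holds for all $L$.
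\end{enumerate}
No constant, and no lower bound on $\lambda$, will depend on $L$.

\subsection{Removing a contour}

\begin{lemma}\label{lem:contours}
In either setting, let $\gamma_1,\dots,\gamma_m$ be contours with exterior label $\alpha$ and disjoint hulls. The probability that they are all contours of $\omega$ is at most $\prod_iq^{c|\gamma_i|}$.
\end{lemma}

\begin{proof}
We may assume that this probability is positive. Let $\cO_\gamma$ be the event that $\cE_\gamma$ holds and that every box of $\cK^{(7)}\setminus\cK$ is clean for its label. It holds whenever $\gamma$ is a contour of $\omega$. It suffices to prove
\begin{equation}\label{eq:step}
\PP\Big(\bigcap_{i\ge1}\cO_{\gamma_i}\Big)\le q^{c|\gamma_1|}\,\PP\Big(\bigcap_{i\ge2}\cO_{\gamma_i}\Big).
\end{equation}
Write $\gamma=\gamma_1$. For $\beta\ne\alpha$, let $I_\beta$ be the set of boxes outside $\cK^{(6)}$ with label $\beta$, and put $\Delta:=\cK^{(6)}\cup\bigcup_{\beta\ne\alpha}I_\beta$. The sets $\partial\Delta$ and $\partial I_\beta$ lie in $\cK^{(7)}\setminus\cK^{(5)}$ and carry the labels $\alpha$ and $\beta$, respectively. Each $I_\beta^-$ is full, and $\Delta^{(1)}$ is the disjoint union of $\cK^{(7)}$ and the sets $I_\beta^-$.

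Let $\fm$ be Gibbsian, and let $F$ be determined by the roots outside $\Delta^{(1)}+s_\alpha$. Apply Lemma~\ref{lem:decouple} to $\Delta$ with the phase $\alpha$. In the resulting factor $M_\alpha(\cdot)$, apply it to each $I_\beta$ in turn with the phase $\beta$. Its hypotheses hold because $\cE_\gamma$ depends only on the tiles meeting $\cK^{(4)}$, and boxes with different labels are not adjacent. In the event that remains, $\cE_\gamma$ holds and every box outside $\cK$ is clean for its label. That event is contained in $\cS_\gamma$, so
\[
\fm(\cO_\gamma\cap F)\le e^{C|\gamma|}\,M_\alpha(\cS_\gamma)\,\fm\big(\Cl_\alpha(\Delta^{(1)})\cap F\big)\prod_{\beta\ne\alpha}\Xi^\infty_\beta(I_\beta^-).
\]
Applying the lemma to each $I_\beta$ with the phase $\alpha$ gives
\[
\fm\big(\Cl_\alpha(\cK^{(7)})\cap F\big)\ge e^{-C|\gamma|}\,\fm\big(\Cl_\alpha(\Delta^{(1)})\cap F\big)\prod_{\beta\ne\alpha}\Xi^\infty_\alpha(I_\beta^-).
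\]

In setting (i), take a packing in $\Omega^L_\alpha(D)$ that has the contour $\gamma$, and a component $I$ of some $I_\beta$. The connected set $\partial I$ is $\beta$-good, hence $\alpha$-dirty. Thus $I$ has diameter less than $L-2$, and $I\subset D$ because $D$ is full. In particular, all $I_\beta$ are empty if $L=0$, and otherwise $\Xi^\infty$ may be replaced by $\Xi^{L-1}$ in both products.

In either setting, Proposition~\ref{prop:ratio} therefore bounds the ratio of the two products by $e^{C|\gamma|}$. By Theorem~\ref{thm:peierls},
\begin{equation}\label{eq:remove}
\fm(\cO_\gamma\cap F)\le q^{c|\gamma|}\,\fm\big(\Cl_\alpha(\cK^{(7)})\cap F\big).
\end{equation}

The supports of $\gamma_2,\dots,\gamma_m$ avoid $\Delta$. So, on $\Cl_\alpha(\partial\Delta)$, the event $\bigcap_{i\ge2}\cO_{\gamma_i}$ coincides with an event $F$ of the permitted kind. In setting (ii), \eqref{eq:step} follows by taking $\fm=\PP$. In setting (i), take $\fm=M_\alpha$, and add to $F$ the requirement that the $\alpha$-dirty boxes outside $\Delta^{(1)}$ lie in $D$ and form components of diameter less than $L$. This requirement holds on $\Omega^L_\alpha(D)$. Conversely, $\Cl_\alpha(\cK^{(7)})\cap F\subset\Omega^L_\alpha(D)$, by what we showed about the components $I$. So~\eqref{eq:remove} again implies~\eqref{eq:step}.
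\end{proof}

Suppose that all cores of a packing are finite and that each box lies in the hulls of finitely many contours. Call the contours with maximal hulls \textbf{external}. The boxes outside these hulls, together with the boundaries of these hulls, form an infinite connected set of good boxes. If its label is $\alpha$, we say that the packing \textbf{has phase $\alpha$}. Then $\alpha$ is the only label whose good boxes have an infinite component.

\begin{lemma}\label{lem:phase}
In setting (i), $\omega$ almost surely has phase $\alpha$. In setting (ii), if $\PP$ is periodic, then $\omega$ almost surely has some phase.
\end{lemma}

\begin{proof}
First let $\PP$ be $\nu_\alpha$ or a periodic Gibbs measure; in the latter case choose any $\alpha$. Suppose that an infinite core exists with positive probability. By periodicity there is $\delta>0$ such that, for every large square $Q$ of $m\times m$ boxes, with probability at least $\delta$ there are at least $\delta m^2$ boxes of $Q$ in infinite cores.

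Modify such a packing as follows. Remove all tiles meeting $Q^{(60)}\setminus Q$. Then take the $\alpha$-aligned close packing in which every second strip is shifted by one unit, and insert those of its tiles that lie in $Q^{(60)}\setminus Q^{(20)}$.

Removing tiles cannot make a bad box good, since a removed tile leaves crowded vacancies. So the bad boxes of $Q$ stay bad. The boxes at distance $1$ to $20$ from $Q$ are now bad, and those at distance $25$ to $55$ are $\alpha$-good. Hence the new packing has a contour of size at least $\delta m^2$, with exterior label $\alpha$, whose hull contains $Q$. By~\eqref{eq:dlr}, this event has probability at least $\delta e^{-C_\lambda m}$, where $C_\lambda$ does not depend on $m$. By Lemma~\ref{lem:contours}, its probability is at most $e^{-\delta m^2}$. This is a contradiction for large $m$.

By~\eqref{eq:M}, a sample of $\PP^L_{\alpha,D}$ differs in finitely many tiles from a packing whose law is absolutely continuous with respect to $\nu_\alpha$. So it has no infinite core either. In all cases, Lemma~\ref{lem:contours} and the Borel--Cantelli lemma show that each box lies in finitely many hulls. In setting (i) we use here that good boxes with labels other than $\alpha$ lie in $D$, which also identifies the phase.
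\end{proof}

\subsection{Disagreement percolation}

\begin{lemma}\label{lem:couple}
Let $\PP,\PP'$ be either two measures $\PP^L_{\alpha,D},\PP^L_{\alpha,D'}$ in setting (i), or two Gibbs measures in setting (ii) that almost surely have phase $\alpha$. Let $A$ be a finite set of boxes and $r\ge0$. In the first case assume that $D\cap A^{(r)}=D'\cap A^{(r)}$. Let $f,g$ take values in $[-1,1]$, with $f$ determined by the roots in $A+s_\alpha$ and $g$ by the roots outside $A^{(r+1)}+s_\alpha$. Then
\[
|\PP(fg)-\PP'(f)\,\PP(g)|\le|A|\,q^{c(r+1)}.
\]
\end{lemma}

\begin{proof}
Say $\alpha$ is vertical, and sample $(\omega,\omega')$ from $\PP\otimes\PP'$. Call a box $B$ \textbf{sealed} if $B^{(1)}$ is $\alpha$-clean in both packings and every column through $B+s_\alpha$ has a common break within that shifted box. This property depends only on $\omega\cup\omega'$.

By Lemma~\ref{lem:contours}, the supports of the external contours of $\omega$ cover a given finite set $J$ with probability at most
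\[
q^{c'|J|}\prod_{B\in J}\Big(1+\sum_{\gamma\,:\,B\in\cK^{(6)}}q^{c|\gamma|/2}\Big)\le(2q^{c'})^{|J|}
\]
for some $c'>0$. The same holds for $\omega'$.

Next consider the boxes $B$ that are not sealed although $B^{(1)}$ is clean in both packings. Given $J$, choose $J'\subset J$ consisting of at least $|J|/4$ pairwise non-adjacent boxes. Condition on the misaligned tiles and on the roots outside $J'+s_\alpha$. The columns through those boxes of $J'$ whose neighborhoods are clean then carry independent gases. By~\eqref{eq:K}, these boxes fail to be sealed independently, each with probability at most $Rq^3\le q$.

The union $\cB$ of these three random sets is therefore $q^c$-rare. Every unsealed box lies in the hull of a component of $\cB$. Let $V$ consist of $A$ and all boxes that can be reached from $A$ through unsealed boxes. By Lemma~\ref{lem:rare}, the event $H:=\{V\subset A^{(r)}\}$ fails with probability at most $9|A|(Cq^c)^{r+1}$.

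On $H$, every box of $V^{(1)}\setminus V$ is sealed. Extend $V+s_\alpha$ up and down along each column to the nearest common break. No tile of either packing crosses the boundary of the resulting region. Exchange the tiles of $\omega$ and $\omega'$ inside it. This preserves $\omega\cup\omega'$, and hence the region, so it is an involution of $H$. It also preserves the total number of tiles in the region.

Dirty boxes are not sealed, so each component of dirty boxes is either exchanged whole or left in place, and no two components merge. Since $D$ and $D'$ agree on $V$, the constraints of setting (i) are preserved. By~\eqref{eq:dlr}, the involution preserves $\PP\otimes\PP'$. It changes the sign of $(f(\omega)-f(\omega'))g(\omega)$, so only $H^c$ contributes to the expectation of this quantity.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:ratio}}\label{sec:induction}

For $L=0$ we have $\Xi^0_\alpha\equiv1$. Let $L\ge1$, and assume the proposition for $L-1$. For every phase $\alpha$, the number $\Xi^L_\alpha(D)$ equals $\Xi^L_{(\ver,0)}$ evaluated at $D$ or at its transpose. So we may take $\alpha=(\ver,0)$.

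Order the boxes lexicographically. For a full set $D$ and $B\in D$, the set $D_B:=\{B'\in D:B'\le B\}$ is full. Telescoping gives
\[
\log\Xi^L_\alpha(D)=\sum_{B\in D}\psi(D,B),\qquad \psi(D,B):=-\log\PP^L_{\alpha,D_B}(B\text{ is $\alpha$-clean}).
\]
By Lemma~\ref{lem:phase}, a dirty box lies in the hull of an external contour with exterior label $\alpha$. By Lemma~\ref{lem:contours}, the last probability is therefore at least $1/2$. Lemma~\ref{lem:couple} with $g=1$ now gives $|\psi(D,B)-\psi(D',B)|\le2^{1-r}$ whenever the full sets $D,D'$ both contain $B^{(r)}$.

Hence $\psi(D,B)$ has a limit $\psi_L$ as $D$ exhausts the plane, and $|\psi(D,B)-\psi_L|\le2^{1-r}$ if $B^{(r)}\subset D$. By translation invariance, $\psi_L$ does not depend on $B$. At most $(2r+1)^2|\partial D|$ boxes satisfy both $B^{(r)}\subset D$ and $B^{(r+1)}\not\subset D$. Summing over $r$ completes the induction.\qed

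\subsection{Proof of Theorem~\ref{thm:main}}

All Gibbs measures now fall under setting (ii). Letting $r\to\infty$ in Lemma~\ref{lem:couple} shows that at most one Gibbs measure almost surely has phase $\alpha$. If it exists, we call it $\mu_\alpha$. By uniqueness it is extremal and invariant under $R\Z^2$.

Let $\mu$ be a periodic Gibbs measure. By Lemma~\ref{lem:phase}, a sample almost surely has a phase. This phase is $\alpha$ exactly when the $\alpha$-good boxes have an infinite component, which is a tail event. Conditioning on these events expresses $\mu$ as a convex combination of the $\mu_\alpha$. In particular, $\mu_\alpha$ exists for at least one $\alpha$.

To prove Item~\ref{it:local}, let $Q$ be a square of at most $C$ boxes with $A\subset Q+s_\alpha$. Lemma~\ref{lem:contours} gives $\mu_\alpha(\Cl_\alpha(Q^{(2)}))\ge1-q^c$. If $E$ is determined by $\omega\cap A$, then Lemma~\ref{lem:decouple} with $D=Q^{(1)}$ gives
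\[
\mu_\alpha\big(E\cap\Cl_\alpha(Q^{(2)})\big)=e^{\pm Cq}\,\nu_\alpha(E)\,\mu_\alpha\big(\Cl_\alpha(Q^{(2)})\big).
\]
This proves the bound in total variation. The one-point estimate follows, since an aligned site is a root under $\nu_\alpha$ with probability $(1-q)/(k-(k-1)q)$.

The image of $\mu_\alpha$ under a lattice symmetry is periodic and extremal, so it equals some $\mu_\beta$. The one-point estimate shows that $\beta$ is the image of $\alpha$. Hence all $2k$ measures exist and are distinct, and each is invariant under the symmetries that fix its phase. This proves Item~\ref{it:inv}.

For Item~\ref{it:decay}, put $d:=\operatorname{dist}(A,A')$. If $d\ge4R$, Lemma~\ref{lem:couple} bounds the covariance by $|A|q^{cd/R}\le|A|e^{-c'qd}$. If $d\le1/q$, the claim is trivial. In the remaining range take two independent samples. Except with probability $C|A|(q^c+e^{-cqd})$, the following hold for every $z\in A$:
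\begin{itemize}
\item the shifted box containing $z$ and its eight neighbors are clean in both samples, by Lemma~\ref{lem:contours};
\item the strip through $z$ has a common break within distance $d/8$ on each side of $z$, by Lemma~\ref{lem:1d}(2).
\end{itemize}
On this event, exchange the two samples between the nearest common breaks around each $z\in A$. As in Lemma~\ref{lem:couple}, this is a measure-preserving involution that changes the sign of $(f(\omega)-f(\omega'))g(\omega)$. Since $q^c\le e^{-c'qd}$ for $d\le4R$, the proof is complete.\qed

\section{On the condition $k\ge3$}\label{sec:remarks}

The hypothesis enters through the inequality $k^2>2k$. A local defect inside a columnar phase requires at least $k^2$ vacancies, whose weight is $q^k$. A box must be longer than the one-dimensional correlation length $1/q$, so it has about $q^{-2}$ sites, up to logarithms. For $k\ge3$, a typical box therefore contains no misaligned tile at all. This is what lets one grid of square boxes serve the phases of both directions. For $k=2$ the two powers balance and our good boxes would not be typical. That case is the theorem of Hadas--Peled~\cite{HP}, so columnar order now holds for every $k\ge2$.

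The square boxes have a price. The rate $\lambda^{-1/k}$ in Theorem~\ref{thm:main} has the order of the inverse correlation length of a single column. Across the columns one expects a rate of order one, as is known for $k=2$, and we do not prove this. We also do not classify the non-periodic Gibbs measures, and we have not tried to find how $\lambda_0$ must grow with $k$.

\end{document}
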